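\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Global solutions by convex minimization]
{Global solutions by convex minimization for systems of $m$ conservation laws in at least $m$ space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Abstract}
Consider $m$ conservation laws with a strictly convex entropy in $d\ge m$ space dimensions. Assume a growth condition, and that no hyperplane is characteristic for all states. We prove that every datum of finite entropy has a global weak solution whose total entropy never exceeds its initial value. If $d>m$ and the flux is Lipschitz, the solution can be chosen to satisfy the local entropy inequality outside the closure of one convergent sequence of times. We also show that Brenier's entropy minimization problem has no duality gap. After a generic, arbitrarily small, linear perturbation of the cost, its convex relaxation is solved by a true weak solution, on time intervals of any length. These results follow from an approximation theorem which has counterexamples whenever $m>d$.

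\subsubsection*{Keywords}
Multidimensional conservation laws, convex entropy, global existence, convex duality, convex integration, measure-valued solutions.

\section*{Introduction}

We study the Cauchy problem
\begin{equation}\label{system}
\partial_tU+\partial_i(F^i(U))=0,\qquad U(0,\cdot)=U_0,
\end{equation}
where $U(t,x)\in\R^m$, $x\in\D=(\R/\mathbb Z)^d$, and $i$ is summed from $1$ to $d$. The fluxes $F^i:\R^m\to\R^m$ are smooth. There is a smooth entropy $E:\R^m\to[0,\infty)$, with positive definite Hessian, and there are entropy fluxes $Q^i$ with $DQ^i=DE\,DF^i$. A weak solution satisfies
\begin{equation}\label{weak}
\iint \partial_tW\cdot U+\partial_iW\cdot F^i(U)+\int_\D W(0,\cdot)\cdot U_0=0
\end{equation}
for all smooth $W$ that vanish for large $t$ (or at $t=T$, for a solution on $[0,T]$). We write $H(V)=\int_\D E(V(x))dx$ and call a solution \emph{admissible} if
\begin{equation}\label{admissible}
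H(U(t))\le H(U_0)\qquad\text{for all }t.
\end{equation}
This is the condition used in weak-strong uniqueness \cite{Da,BDS}. Its local counterpart is the inequality between distributions
\begin{equation}\label{local}
\partial_t(E(U))+\partial_i(Q^i(U))\le0.
\end{equation}

Global existence is classical for $m=1$ \cite{Kr}. For $d=1$ it is known for data of small variation \cite{Gl} and for classes of $2\times2$ systems \cite{Di1}. When $m,d\ge2$, $BV$ estimates generally fail \cite{Ra}, and weak solutions have been constructed for special equations only. These include the Keyfitz--Kranzer system \cite{AD} and, through the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, the Euler equations. In particular, Boutros and Markfelder \cite{BM} treat a dense set of data for isentropic flow, and Demmel and Wiedemann \cite{DW} obtain admissible solutions of the incompressible equations for all $L^2$ data. For general systems, the global theories known to us replace weak solutions by measure-valued or energy-variational ones \cite{Di2,FKMT,EL}.

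Brenier \cite{Br1,Br2} proposed to minimize the time integral of the entropy over all weak solutions, and to pass to the dual problem, which is concave. In \cite{Br1} this recovers smooth solutions for short times and, for the Burgers equation, the entropy solution at the final time. What happens past shocks for general systems is left open there. The dual problem has since been developed for several fluid models, see \cite{Vo}. Two questions come first for a general system. Are there any weak solutions to minimize over? Does the convex problem describe them, or only their measure-valued relaxation?

We answer both questions when $m\le d$, under two standing assumptions. The first is that, for some $1<p<\infty$ and $c,C>0$,
\begin{equation}\label{G}
c|V|^p-C\le E(V)\le C(1+|V|^p),\qquad |F(V)|\le C(1+|V|^p),
\end{equation}
so that (\ref{weak}) makes sense for fields of finite entropy. The second is that no hyperplane of space-time is characteristic for all states:
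\begin{equation}\label{N}
\forall\,\xi\in\R^{1+d}\setminus\{0\},\quad\exists\,V\in\R^m,\qquad
\det\big(\xi_0\,\mathrm{Id}+\xi_iDF^i(V)\big)\ne0.
\end{equation}
We need neither small data, nor strict hyperbolicity, nor a second entropy.

The proofs combine two observations. First, when $m\le d$, the Rankine--Hugoniot relations between two given states are $m$ linear equations for a normal vector in $\R^{1+d}$. They always have a nonzero solution, and (\ref{N}) allows the resulting plane waves to be localized. Second, convex integration needs a regular starting point, and regularization damages the initial datum. We repair the datum exactly by mixing in, with a small weight, a relaxed solution issued from an extrapolated datum. This uses nothing about the shape of the flux. The idea of creating room in (\ref{admissible}) by restarting and taking a convex combination comes from \cite{DW}, which is the closest earlier work. There, the regularization error is absorbed through the algebraic structure of the Euler equations.

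Sections \ref{s-exist} and \ref{s-recover} state the existence and recovery theorems. Section \ref{s-relax} states the approximation theorem behind them. It is proved in section \ref{s-proof}, and the other theorems are deduced in section \ref{s-deduce}.

\section{Global existence of solutions}\label{s-exist}

Solutions in $L^\infty(0,\infty;L^p)$ are identified with their weakly continuous representatives.

\begin{Theorem}\label{existence}
Let $m\le d$. For every $U_0\in L^p(\D;\R^m)$, problem (\ref{system}) has an admissible weak solution on $[0,\infty)$. Either this solution is unique, and then $H(U(t))$ is constant, or there are uncountably many.
\end{Theorem}

\begin{Theorem}\label{entropic}
Let $m<d$, let $DF$ be bounded, and let $\varepsilon>0$.

(i) Every $U_0\in L^p$ has a global admissible weak solution that satisfies (\ref{local}) on $((0,\infty)\setminus\Sigma)\times\D$. Here $\Sigma$ is empty, or is the closure of a nonincreasing sequence of times and has diameter less than $\varepsilon$.

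(ii) Every $U_0\in L^p$ has a global weak solution that satisfies (\ref{local}) on all of $(0,\infty)\times\D$, with $H(U(t))\le H(U_0)+\varepsilon$ for all $t$.

(iii) For a dense set of $U_0\in L^p$, there is a global admissible weak solution that satisfies (\ref{local}) on all of $(0,\infty)\times\D$.
\end{Theorem}

\subsubsection*{Remark: which systems are covered}
Theorem \ref{existence} applies to $2\times2$ systems in the plane and to $3\times3$ systems in space. Theorem \ref{entropic} applies to $2\times2$ systems in space. A quadratic example for the former is
$$
\partial_tu+(\partial_1+\mathrm i\,\partial_2)\bar u^2=0,\qquad u\in\mathbb C,\qquad E=|u|^2/2,
$$
whose characteristic speeds are $\pm2|u|$ in every direction.

Condition (\ref{N}) is generic. It is open, by compactness of the unit sphere. To see that it is dense, recall that the fluxes with entropy $E$ are those of the form $F^i=\nabla\psi^i\circ\nabla E$. Fix distinct states $V_0,\dots,V_d$. The resultant of the $d+1$ corresponding determinants in (\ref{N}) is a polynomial in the Hessians of the $\psi^i$ at these states. It is nonzero when $DF^i(V_j)=b^i_j\,\mathrm{Id}$ with $b_0,\dots,b_d$ affinely independent. Hence (\ref{N}) holds after an arbitrarily small smooth perturbation, supported near the $V_j$.

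\subsubsection*{Remark: what is not proved}
We do not know whether $\Sigma$ can always be taken empty in (i). So the existence of solutions satisfying both (\ref{admissible}) and (\ref{local}) everywhere remains open for arbitrary data. The compressible Euler equations have $m>d$ and are not covered.

\section{Recovery of weak solutions}\label{s-recover}

Fix $T>0$ and $U_0\in L^p$. For $\Phi\in L^{p'}((0,T)\times\D;\R^m)$, let
$$
I(\Phi)=\inf\Big\{\int_0^T\!\!\int_\D E(U)-\Phi\cdot U\;:\;U\in L^p\text{ is a weak solution on }[0,T]\Big\},
$$
$$
J(\Phi)=\sup_{W(T,\cdot)=0}\;-\int_0^T\!\!\int_\D K(\partial_tW+\Phi,DW)-\int_\D W(0,\cdot)\cdot U_0,
$$
where $W$ is smooth and
$$
K(\alpha,\beta)=\sup_{V\in\R^m}\;\alpha\cdot V+\beta_i\cdot F^i(V)-E(V).
$$
For $\Phi=0$ these are the two problems of \cite{Br1}. The inequality $J\le I$ follows at once from (\ref{weak}).

\begin{Theorem}\label{recovery}
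Let $m\le d$.

(i) $I(\Phi)=J(\Phi)$ for every $\Phi$. The function $J$ is finite, concave and continuous, and is Fr\'echet differentiable on a dense $G_\delta$ subset of $L^{p'}$.

(ii) If $J$ is Fr\'echet differentiable at $\Phi$, then $U=-J'(\Phi)$ is a weak solution, and it is the only minimizer for $I(\Phi)$.

(iii) Every weak solution $U\in L^p((0,T)\times\D)$ is obtained in this way.
\end{Theorem}

Thus the weak solutions, with or without shocks, are exactly the Fr\'echet derivatives of the convex function $-J$. The same holds for admissible solutions when (\ref{admissible}) is added as a constraint; see section \ref{s-deduce}. We do not claim that a generic $\Phi$ selects a physically preferred solution. Generic linear costs were used by Bressan \cite{Bre} to find extremal solutions of ordinary differential inclusions.

\section{Relaxed solutions}\label{s-relax}

We treat two settings together.

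\smallskip
\noindent(A) $m\le d$. We put $k=m$ and $Z(V)=(V,F(V),E(V))$. For $z=(U,B,e)$ and $\xi\in\R^{1+d}$, we write $z\cdot\xi=\xi_0U+\xi_iB^i\in\R^k$.

\smallskip
\noindent(B) $m<d$ and $DF$ is bounded. We put $k=m+1$ and $Z(V)=(V,F(V),E(V),Q(V))$. For $z=(U,B,e,q)$, we write
$$
z\cdot\xi=(\xi_0U+\xi_iB^i,\ \xi_0e+\xi_iq^i)\in\R^k.
$$

In both settings $k\le d$. We denote by $\Div$ the space-time operator with symbol $z\cdot\xi$. Let $\C$ be the closed convex hull of $Z(\R^m)$, let $\ri\C$ be its relative interior, and let $L$ be the linear span of $\C-\C$.

Convexity and (\ref{G}) give $|\nabla E(V)|\le C(1+|V|^{p-1})$. So $H$ is Lipschitz on bounded subsets of $L^p$, and $|Q|\le C(1+E)$ in setting (B). Consequently
\begin{equation}\label{bounds}
\delta(z):=e-E(U)\ge0,\qquad |z|\le C(1+e),\qquad\forall z\in\C.
\end{equation}
We say that a Radon measure $z$ \emph{has values in} $\C$ if $\int\varphi\,dz\in\C$ for every continuous, compactly supported probability density $\varphi$. By (\ref{G}) and (\ref{bounds}), its component $U$ is then a function, locally in $L^p$. Moreover, (\ref{bounds}) holds between measures.

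\begin{Definition}
A \emph{relaxed solution of level} $M$ on $[s,\infty)$, with initial state $U_s\in L^p$, is a measure $z$ on $[s,\infty)\times\D$ with values in $\C$ such that:

(a) $e(\mathcal I\times\D)\le M|\mathcal I|$ for every interval $\mathcal I$;

(b) identity (\ref{weak}) holds with $B,s,U_s$ in place of $F(U),0,U_0$.

\noindent In setting (B), $z$ is \emph{dissipative} on an open set of times if $\partial_te+\partial_iq^i\le0$ there. In setting (A), this word imposes no condition.
\end{Definition}

These are the moments of measure-valued solutions, with concentrations allowed. The map $t\mapsto U(t)$ is weakly continuous in $L^p$, and $H(U(t))\le M$ for every $t$. The relaxed solutions with given level and initial state form a convex set. It is compact and metrizable for the convergence of measures against $C_c$ functions, which is the topology used below. This convergence implies local weak convergence of $U$ in $L^p$. Since time slices carry no mass, the \emph{defect}
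$$
\delta_{\mathcal I}(z)=e(\mathcal I\times\D)-\int_{\mathcal I}H(U(t))dt
$$
is upper semicontinuous for every bounded interval $\mathcal I$.

\begin{Lemma}\label{basic}
(i) If $z$ has values in $\C$ and $\delta_{\mathcal I}(z)=0$, then $z=Z(U)$ on $\mathcal I\times\D$.

(ii) For all $s$ and $V\in L^p$, there is a relaxed solution $X[s,V]$ on $[s,\infty)$, of level $H(V)$, with initial state $V$. In setting (B) it satisfies, for all test functions $\varphi\ge0$,
\begin{equation}\label{initial}
\int\partial_t\varphi\,de+\partial_i\varphi\,dq^i+\int_\D\varphi(s,\cdot)E(V)\ge0.
\end{equation}
\end{Lemma}

\subsubsection*{Proof of Lemma \ref{basic}}
(i) Write $E(V|U)=E(V)-E(U)-\nabla E(U)\cdot(V-U)$. For fixed $U\in\R^m$ and $\eta>0$, strict convexity and (\ref{G}) give
$$
|Z(V)-Z(U)|\le\eta+C_{\eta,U}E(V|U),\qquad\forall V\in\R^m.
$$
The right-hand side is affine in $Z(V)$, so the inequality extends to $\C$. Hence a point of $\C$ with $\delta=0$ belongs to $Z(\R^m)$. If $\delta_{\mathcal I}(z)=0$, then $z$ is absolutely continuous on $\mathcal I\times\D$ by (\ref{bounds}), and we apply this fact at its Lebesgue points.

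(ii) In setting (A), let $\mathcal V$ be the inverse of the diffeomorphism $\nabla E$ of $\R^m$. Let $\Pi_n$ be the orthogonal projection onto trigonometric polynomials of degree at most $n$. We seek $U^n=\mathcal V(\Lambda^n)$, with $\Lambda^n=\Pi_n\Lambda^n$, such that
$$
\Pi_n\big(\partial_tU^n+\partial_i(F^i(U^n))\big)=0.
$$
This is an ordinary differential equation for $\Lambda^n$, because $D\mathcal V$ is positive definite. Testing with $\Lambda^n$ shows that $H(U^n)$ is constant. Thus $\Lambda^n$ stays bounded in $L^{p'}$ and exists globally. We can choose $U^n(s)\to V$ in $L^p$, by first approximating $V$ by continuous functions. Any limit point of $Z(U^n)$ is then a relaxed solution as required.

In setting (B), we solve instead
$$
\partial_tU^n+\partial_i(F^i(U^n))=n^{-1}\Delta U^n
$$
with smooth data converging to $V$ in $L^p$. Since $DF$ is bounded, Duhamel's formula gives global smooth solutions. They satisfy
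$$
\partial_t(E(U^n))+\partial_i(Q^i(U^n))\le n^{-1}\Delta(E(U^n)),
$$
and again we take a limit point of $Z(U^n)$. \qed

\medskip
Let $z^0$ be a dissipative relaxed solution of level $M$ on $[0,\infty)$, and set
$$
t_*=\inf\{t\ge0\;:\;H(U^0(t))<M\}.
$$
If $t_*=\infty$, put $\Sigma=\emptyset$. Otherwise choose any times
\begin{equation}\label{times}
s_1\ge s_2\ge\dots\to t_*,\qquad H(U^0(s_j))<M,
\end{equation}
and put $\Sigma=\{t_*,s_1,s_2,\dots\}$. The sequence may be constant if $H(U^0(t_*))<M$.

\begin{Theorem}\label{approx}
There are weak solutions $U^n$ on $[0,\infty)$, with the same initial state as $z^0$, such that $H(U^n(t))\le M$ for all $t$ and $Z(U^n)\to z^0$. In setting (B) they satisfy (\ref{local}) on $((0,\infty)\setminus\Sigma)\times\D$.
\end{Theorem}

Both the datum and the level are preserved exactly. For the incompressible Euler equations, approximation of measure-valued solutions by weak solutions goes back to Sz\'ekelyhidi and Wiedemann \cite{SW}. Our restriction on the dimension cannot be weakened:

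\begin{Proposition}\label{sharp}
For every $m>d$, there is a system satisfying (\ref{G}) and (\ref{N}) with a relaxed solution $(U,B,e)$ that is not the limit of $(U^n,F(U^n),E(U^n))$ for any sequence of weak solutions.
\end{Proposition}

The proof, which adapts the two-state rigidity argument of \cite{CFKW}, is given in Appendix 2.

\section{Proof of Theorem \ref{approx}}\label{s-proof}

We first remove the defect of a continuous field with values in $\ri\C$. We then reduce the general case to this one, and conclude by Baire's theorem. We write $y=(t,x)$.

\subsection{Localized waves}

\begin{Lemma}\label{wave}
Let $A\ne0$ be a multiple of some $Z(V)-Z(V')$. Let $\varphi$ be smooth and supported in a small ball of $\R\times\D$. There are $\xi\in\R^{1+d}$, with $(\xi_1,\dots,\xi_d)\ne0$, and smooth $L$-valued fields $w_\lambda$, supported in the support of $\varphi$, such that
$$
\Div w_\lambda=0,\qquad w_\lambda(y)=\varphi(y)\sin(\lambda\,\xi\cdot y)A+O(\lambda^{-1})
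$$
uniformly as $\lambda\to\infty$.
\end{Lemma}

\subsubsection*{Proof of Lemma \ref{wave}}
Since $k\le d$, there is $\xi\ne0$ with $A\cdot\xi=0$. Its spatial part is nonzero because $V\ne V'$. This is the only use of the restriction on $m$ in the whole proof.

We claim that $z\mapsto z\cdot\xi$ maps $L$ onto $\R^k$. If not, some nonzero $(\mu,\mu_0)\in\R^m\times\R$, with $\mu_0=0$ in setting (A), makes
$$
\mu\cdot(\xi_0v+\xi_iF^i(v))+\mu_0(\xi_0E(v)+\xi_iQ^i(v))
$$
independent of $v\in\R^m$. Differentiation gives
$$
(\mu+\mu_0\nabla E(v))^{T}\big(\xi_0\,\mathrm{Id}+\xi_iDF^i(v)\big)=0.
$$
The first factor vanishes for at most one $v$, since $\nabla E$ is injective. By continuity the second factor is singular for all $v$, which contradicts (\ref{N}).

Choose a linear map $R:\R^k\to L$ with $(Rf)\cdot\xi=f$. For $\zeta\in\R^{1+d}$, define the $k\times k$ matrix $G(\zeta)$ by $G(\zeta)f=(Rf)\cdot\zeta$, and set
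$$
\mathcal P(\zeta)=\det G(\zeta)\,A-R\big(\mathrm{adj}\,G(\zeta)\,(A\cdot\zeta)\big).
$$
This is an $L$-valued homogeneous polynomial of degree $k$. It satisfies $\mathcal P(\zeta)\cdot\zeta=0$ for all $\zeta$, and $\mathcal P(\xi)=A$. With $h$ periodic and $h^{(k)}=\sin$, we take
$$
w_\lambda=\lambda^{-k}\,\mathcal P(\partial)\big[\varphi(y)h(\lambda\,\xi\cdot y)\big].
$$
The required properties follow from the Leibniz rule. \qed

\subsection{Removing the defect of a continuous field}

\begin{Proposition}\label{oscillate}
Let $\mathcal I$ be a bounded open interval, and let $Y:\overline{\mathcal I}\times\D\to\ri\C$ be continuous. Let $\mathcal N$ be a weakly open neighborhood of $0$ in $L^2(\mathcal I\times\D)$, and let $\varepsilon>0$. There is $w\in C_c^\infty(\mathcal I\times\D;L)$ such that
\begin{equation}\label{constraints}
\Div w=0,\qquad w\in\mathcal N,\qquad\sup_t\Big|\int_\D w(t,x)dx\Big|<\varepsilon,
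\end{equation}
$Y+w$ has values in $\C$, and $\delta_{\mathcal I}(Y+w)<\varepsilon$.
\end{Proposition}

\subsubsection*{Proof of Proposition \ref{oscillate}}
Let $\C_r$ be the convex hull of $Z(\{|V|\le r\})$. For large $r$, these compact sets have the same affine hull as $\C$, and their relative interiors increase to $\ri\C$. Fix such an $r$ for which $Y$ takes its values in $\ri\C_r$. Below, positive constants $c$ may depend on $r$.

We select segments as in \cite{DS}. A point $z\in\ri\C_r$ is a convex combination $\sum\theta_jZ(V_j)$ of at most $N=1+\dim L$ points, with $|V_j|\le r$. Let $\theta_1$ be the largest weight, let $j$ maximize $\theta_j|Z(V_j)-Z(V_1)|$, and put
$$
A=\tfrac12\theta_j(Z(V_j)-Z(V_1)).
$$
Then $z\pm2A\in\C_r$. Moreover $\delta$ is Lipschitz on $\C_r$ and vanishes at $Z(V_1)$. Therefore
\begin{equation}\label{segment}
z\pm A\in\ri\C_r,\qquad|A|\ge\frac{|z-Z(V_1)|}{2N}\ge c\,\delta(z).
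\end{equation}

Let $\mathcal A$ be the set of $w\in C_c^\infty(\mathcal I\times\D;L)$ that satisfy (\ref{constraints}) and for which $Y+w$ takes its values in $\ri\C_r$. It contains $0$. We claim that, for every $w\in\mathcal A$,
\begin{equation}\label{gain}
\sup_{w'\in\mathcal A}\|Y+w'\|^2_{L^2}\ge\|Y+w\|^2_{L^2}+c\iint\delta(Y+w)^2.
\end{equation}
The supremum is finite, so the proposition follows by taking a maximizing sequence.

To prove (\ref{gain}), put $\tilde Y=Y+w$. For each $y_0\in\mathcal I\times\D$ with $\delta(\tilde Y(y_0))>0$, choose $A$ as in (\ref{segment}) for $z=\tilde Y(y_0)$. On every sufficiently small closed ball centered at $y_0$, we have $\tilde Y\pm A\in\ri\C_r$ and $\delta(\tilde Y)\le2\delta(\tilde Y(y_0))$. By Vitali's covering theorem, finitely many disjoint balls of this kind carry at least half of $\iint\delta(\tilde Y)^2$.

In each of them apply Lemma \ref{wave}, with $0\le\varphi\le1$ and $\varphi=1$ on half of the ball. Let $w_\lambda$ be the sum of the resulting fields. As $\lambda\to\infty$, $w_\lambda$ tends weakly to $0$. Its spatial mean tends to $0$ uniformly in $t$, because the spatial frequencies are nonzero. For large $\lambda$, $\tilde Y+w_\lambda$ stays in $\ri\C_r$, so $w+w_\lambda\in\mathcal A$. Finally, (\ref{segment}) gives
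$$
\lim_{\lambda\to\infty}\|\tilde Y+w_\lambda\|_{L^2}^2-\|\tilde Y\|_{L^2}^2
=\lim_{\lambda\to\infty}\|w_\lambda\|_{L^2}^2\ge c\iint\delta(\tilde Y)^2,
$$
which proves (\ref{gain}). \qed

\subsection{Regularization with exact data}

For $t<t_*$ we have $H(U^0(t))=M$. So $z^0$ has no defect before $t_*$. If $t_*=\infty$, Lemma \ref{basic}(i) already proves the theorem. Assume $t_*<\infty$.

Let $\mathcal S$ be the set of relaxed solutions of level $M$ that have the same initial state as $z^0$, coincide with $z^0$ before $t_*$, and are dissipative on $(0,\infty)\setminus\Sigma$. It is a compact, convex, metrizable set containing $z^0$.

\begin{Proposition}\label{density}
Let $(a,b)$ be a connected component of $(t_*,\infty)\setminus\Sigma$, and let $\mathcal I\subset(a,b)$ be a bounded open interval. Every $z\in\mathcal S$ is a limit of elements $z'\in\mathcal S$ with $\delta_{\mathcal I}(z')\to0$.
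\end{Proposition}

\subsubsection*{Proof of Proposition \ref{density}}
The time $a$ is one of the $s_j$, and so is $b$ if it is finite. When $b=\infty$, all statements about time $b$ are to be omitted. After replacing $z$ by $(1-\gamma)z+\gamma z^0$ with $\gamma$ arbitrarily small, (\ref{times}) lets us assume
\begin{equation}\label{slack}
H(U(a))<M,\qquad H(U(b))<M.
\end{equation}

\emph{Step 1: mollification.} Let $\hat z$ equal $z$ on $[a,b)$ and $X[b,U(b)]$ on $[b,\infty)$. This is a relaxed solution of level $M$. It is also dissipative across $t=b$. Indeed, in setting (B), let $\varphi\ge0$ be a test function supported in $\{t>a\}$. Cutting it off just before $b$ gives
$$
\int_{t<b}\partial_t\varphi\,de+\partial_i\varphi\,dq^i
\ge\liminf_{h\downarrow0}\frac1h\int_{b-h<t<b}\varphi\,de
\ge\int_\D\varphi(b,\cdot)E(U(b)),
$$
by (\ref{bounds}) and weak lower semicontinuity. It remains to add (\ref{initial}).

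Fix a constant $z_*\in\ri\C$, with components $U_*,e_*$, and set
$$
Y=(1-\kappa)\,\hat z*\eta+\kappa z_*.
$$
Here $0<\kappa<1$, and $\eta$ is the product of a time mollifier supported in $(-\tau,0)$ and a space mollifier at scale $\ell$. Thus $Y(t)$ only involves $\hat z$ on $(t,t+\tau)$. The field $Y$ is smooth on $[a,\infty)\times\D$ and takes its values in $\ri\C$. It is a dissipative relaxed solution of level $M+\kappa e_*$.

Let first $\tau\to0$, and then $\ell,\kappa\to0$. Then $Y\to\hat z$. Spatial mollification turns weak continuity in time into strong continuity, so also
\begin{equation}\label{ends}
U_Y(a)\to U(a),\qquad U_Y(b)\to U(b)\qquad\text{strongly in }L^p.
\end{equation}

\emph{Step 2: correction at time $a$.} Fix $0<\theta<1$. Take $w$ from Proposition \ref{oscillate}, extended by zero, and define on $[a,b)$
$$
z'=(1-\theta)(Y+w)+\theta X[a,V],\qquad V=U_Y(a)+\frac{U(a)-U_Y(a)}{\theta}.
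$$
This measure has values in $\C$, satisfies $\partial_tU'+\partial_iB'^i=0$, and is dissipative on $(a,b)$. Its state at time $a$ is
$$
(1-\theta)U_Y(a)+\theta V=U(a).
$$
We may therefore put $z'=z$ before $a$. On $[a,b)$, the level of $z'$ is at most
$$
(1-\theta)(M+\kappa e_*+\varepsilon)+\theta H(V).
$$
For fixed $\theta$, (\ref{ends}) gives $V\to U(a)$ in $L^p$. By (\ref{slack}), both $H(V)$ and this level are less than $M$ once $\varepsilon$ and the parameters of Step 1 are small enough.

Both $Y+w$ and $X[a,V]$ then have level at most $M+1$. Since $H$ is Lipschitz on bounded sets,
\begin{equation}\label{errors}
\begin{gathered}
\delta_{\mathcal I}(z')\le\varepsilon+C\theta,\\
\|U'(b)-U(b)\|_{L^p}\le\|U_Y(b)-U(b)\|_{L^p}+C\theta,
\end{gathered}
\end{equation}
where $C$ depends only on the system, $M$ and $\mathcal I$.

\emph{Step 3: correction at time $b$.} Fix $0<\theta'<1$ and define on $[b,\infty)$
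$$
z'=(1-\theta')z+\theta'X[b,V'],\qquad V'=U(b)+\frac{U'(b)-U(b)}{\theta'}.
$$
The states on the two sides of $b$ agree. For fixed $\theta'$, (\ref{slack}), (\ref{ends}) and (\ref{errors}) give $H(V')<M$ when $\theta$, and then the remaining parameters, are small. No entropy inequality is required at $a,b\in\Sigma$. Hence $z'\in\mathcal S$.

We choose $\theta'$ first, then $\theta$, then $\kappa$ and $\ell$, then $\tau$, and finally $\varepsilon$ and $\mathcal N$. In this order, $z'$ can be made arbitrarily close to $z$ and $\delta_{\mathcal I}(z')$ arbitrarily small. \qed

\subsection{Conclusion}
Cover $(t_*,\infty)\setminus\Sigma$ by countably many intervals $\mathcal I$ as in Proposition \ref{density}. Each set $\{z\in\mathcal S:\delta_{\mathcal I}(z)<1/n\}$ is dense, and it is open by upper semicontinuity. By Baire's theorem, the intersection of these sets is dense in $\mathcal S$. Its elements have no defect at all, because they have none before $t_*$ and $\Sigma\times\D$ carries no mass. By Lemma \ref{basic}(i) they are of the form $Z(U)$. Membership in $\mathcal S$ then says that $U$ is a weak solution with the stated properties. This proves Theorem \ref{approx}. \qed

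\section{Proof of Theorems \ref{existence}, \ref{entropic} and \ref{recovery}}\label{s-deduce}

We shall use the following standard fact, for $U\in L^p$ on a set of finite measure:
\begin{equation}\label{strong}
\int E(U^n|U)\to0\quad\Longrightarrow\quad U^n\to U\text{ in }L^p.
\end{equation}
Indeed, $U^n$ is bounded in $L^p$ and converges in measure, hence weakly. So $\int E(U^n)\to\int E(U)$, and $|U^n|^p$ is equi-integrable.

\subsubsection*{Proof of Theorem \ref{existence}}
We work in setting (A). Let $\mathcal S_0$ be the compact convex set of relaxed solutions with initial state $U_0$ and level $M=H(U_0)$. It contains $X[0,U_0]$. The admissible weak solutions are its elements with no defect. They form a $G_\delta$ set, which is dense by Theorem \ref{approx}. In particular they exist. If $\mathcal S_0$ has more than one element, it has no isolated point, and a dense $G_\delta$ subset is uncountable.

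Suppose that $\mathcal S_0=\{Z(U)\}$ and that $H(U(s))<M$ for some $s$. Replace $Z(U)$ after time $s$ by
$$
(1-\kappa)X\Big[s,\frac{U(s)-\kappa U_*}{1-\kappa}\Big]+\kappa z_*,\qquad z_*\in\ri\C.
$$
For small $\kappa$ this gives an element of $\mathcal S_0$. The function $\delta$ is concave, nonnegative and not identically zero on $\C$, so $\delta(z_*)>0$. The new element therefore has a positive defect, a contradiction. \qed

\subsubsection*{Proof of Theorem \ref{entropic}}
Apply Theorem \ref{approx} in setting (B) to $z^0=X[0,U_0]$. For (i), take $M=H(U_0)$ and $s_1<t_*+\varepsilon$. For (ii), take $M=H(U_0)+\varepsilon$, so that $t_*=0$, and choose $\Sigma=\{0\}$.

For (iii), let $U^n$ be given by (ii) with $\varepsilon=1/n$. By (\ref{local}), $H(U^n(t))$ agrees almost everywhere with a nonincreasing function. By weak continuity, we can choose Lebesgue points $t_n>0$ of $H(U^n(\cdot))$ so small that $U^n(t_n)\rightharpoonup U_0$. Since $H(U^n(t_n))\le H(U_0)+1/n$, this convergence is strong by (\ref{strong}). The solution $U^n(t_n+\cdot)$ satisfies (\ref{local}). It satisfies (\ref{admissible}) almost everywhere, hence everywhere by lower semicontinuity. \qed

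\subsubsection*{Proof of Theorem \ref{recovery}}
We work in setting (A). Let $\mathcal M$ be the convex set of finite measures on $[0,T]\times\D$ with values in $\C$. Consider the convex problem
\begin{equation}\label{P}
P(\Phi)=\min\ c_\Phi(z),\qquad c_\Phi(z)=e([0,T]\times\D)-\iint\Phi\cdot U,
\end{equation}
over the $z\in\mathcal M$ that satisfy (\ref{weak}) with $B$ in place of $F(U)$. Such $z$ exist by Lemma \ref{basic}. By (\ref{G}), (\ref{bounds}) and Young's inequality, the sublevel sets of $c_\Phi$ in $\mathcal M$ are weak-$*$ compact. So the minimum is attained.

\begin{Proposition}\label{duality}
$P(\Phi)\le J(\Phi)$.
\end{Proposition}

This is a separation argument, given in Appendix 1. Since $J\le I$, the equality in (i) will follow from $I\le P$.

Let $z$ be a minimizer in (\ref{P}). Apply Lemma \ref{basic}(ii) to the flux $-F$ and the datum $U_0$. Reversing time and the sign of $B$, we obtain an extension of $z$ to $t<0$. The extended measure has values in $\C$ and satisfies $\Div z=0$ for $t<T$. Also $U(t)\rightharpoonup U_0$ as $t\uparrow0$.

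Put $Y=z*\eta$ on $[0,T]\times\D$, where $\eta$ is as in section \ref{s-proof} but has time support in $(0,\tau)$. As $\tau\to0$ and then $\ell\to0$, we have
$$
U_Y(0)\to U_0\text{ in }L^p,\qquad\limsup c_\Phi(Y)\le P(\Phi).
$$
Continue $Y$ after time $T$ by $X[T,U_Y(T)]$, and form
$$
z^0=(1-\theta)Y+\theta X\Big[0,\ U_Y(0)+\frac{U_0-U_Y(0)}\theta\Big].
$$
This is a relaxed solution of some finite level, with initial state $U_0$. If $\theta$ is chosen small, and then $\ell$ and $\tau$, its cost exceeds $P(\Phi)$ by as little as we wish. The cost is continuous on relaxed solutions of a fixed level. So Theorem \ref{approx} gives $I(\Phi)\le c_\Phi(z^0)$, and we conclude that $I=J=P$.

The finite function $-I$ is a supremum of continuous affine functions on a Banach space. It is therefore convex and continuous. Asplund's theorem \cite{As} says that a continuous convex function on a Banach space with separable dual is Fr\'echet differentiable on a dense $G_\delta$ set. This proves (i).

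For (ii) we use \v Smulyan's classical argument. Let $U=-J'(\Phi)$, and let $z^n$ be any minimizing sequence in (\ref{P}), with $c_\Phi(z^n)=J(\Phi)+\varepsilon_n$. For every $\Psi\in L^{p'}$,
$$
J(\Phi+\Psi)\le J(\Phi)+\varepsilon_n-\langle\Psi,U^n\rangle,
$$
so $\langle\Psi,U^n-U\rangle\le\varepsilon_n+o(\|\Psi\|)$. Take the supremum over $\|\Psi\|=r$, let $n\to\infty$, divide by $r$, and let $r\to0$. This gives $U^n\to U$ in $L^p$. Since $I=P$, the sequence can be chosen to consist of weak solutions. Then (\ref{G}) shows that $U$ is a weak solution and a minimizer. Applied to constant sequences, the argument shows that every minimizer of (\ref{P}) has first component $U$. Comparing costs shows that it has no defect. Hence $Z(U)$ is the only minimizer of the convex problem (\ref{P}).

For (iii), let $U$ be a weak solution and put $\Phi=\nabla E(U)\in L^{p'}$. The cost of another weak solution $\tilde U$ exceeds that of $U$ by $\iint E(\tilde U|U)$. For $\Psi\ne0$, choose a weak solution $U_\Psi$ that attains $I(\Phi+\Psi)$ up to $\|\Psi\|^2$. As $\Psi\to0$, these are bounded in $L^p$ and minimizing for $I(\Phi)$. So $U_\Psi\to U$ by (\ref{strong}), and
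$$
0\ge I(\Phi+\Psi)-I(\Phi)+\langle\Psi,U\rangle\ge-\langle\Psi,U_\Psi-U\rangle-\|\Psi\|^2=o(\|\Psi\|).
$$
Thus $J'(\Phi)=-U$. \qed

\subsubsection*{Remark: recovery of admissible solutions}
By Theorem \ref{approx}, the infimum of the cost over global admissible weak solutions equals the minimum of $c_\Phi$ over the convex set $\mathcal S_0$. The last three paragraphs of the proof apply to this value function as well. So, for every $T$ and a dense $G_\delta$ set of $\Phi$, minimizing $c_\Phi$ over $\mathcal S_0$ determines a single field on $[0,T]$, and it is an admissible weak solution there.

\section{Appendix 1: Proof of Proposition \ref{duality}}

Let $\mathcal T$ be the space of smooth $W$ with $W(T,\cdot)=0$. Give its algebraic dual $\mathcal T^*$ the topology of pointwise convergence. For $z\in\mathcal M$, define $\rho(z)\in\mathcal T^*$ by
$$
\langle\rho(z),W\rangle=-\iint\partial_tW\cdot U-\int\partial_iW\cdot dB^i-\int_\D W(0,\cdot)\cdot U_0.
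$$
The set
$$
\{(\rho(z),r)\;:\;z\in\mathcal M,\ r\ge c_\Phi(z)\}\subset\mathcal T^*\times\R
$$
is convex. It is closed, because $\rho$ is continuous and $c_\Phi$ has compact sublevel sets. It contains $(0,P(\Phi))$, but not $(0,P(\Phi)-\varepsilon)$ for $\varepsilon>0$. By the Hahn--Banach theorem, the latter point is strictly separated from the set by some $(W,\alpha)\in\mathcal T\times\R$. Comparing the two points shows that $\alpha\ne0$. After normalizing to $\alpha=1$, we get
$$
c_\Phi(z)+\langle\rho(z),W\rangle\ge P(\Phi)-\varepsilon,\qquad\forall z\in\mathcal M.
$$
Take $z=Z(U)$, where $U(t,x)$ maximizes the expression defining $K(\partial_tW+\Phi,DW)$ over the first $n$ points of a dense sequence in $\R^m$. As $n\to\infty$, monotone convergence gives
$$
-\iint K(\partial_tW+\Phi,DW)-\int_\D W(0,\cdot)\cdot U_0\ge P(\Phi)-\varepsilon.
$$
Hence $J(\Phi)\ge P(\Phi)$. \qed

\section{Appendix 2: Proof of Proposition \ref{sharp}}

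Let $m>d$, let $\mathbf e_1,\dots,\mathbf e_m$ be the canonical basis, and take $E=|V|^2/2$. Choose an even $g\in C_c^\infty(\R)$ such that $s^2/2-g(s)$ is minimal exactly at $s=\pm1$. Let $F^i=\nabla\psi^i$, with
$$
\psi^1=V_1V_m+V_1g(V_m),\qquad\psi^i=V_iV_m\quad(2\le i\le d).
$$
The function
$$
N(V)=E(V)-F^1_1(V)+V_m=|V|^2/2-g(V_m)
$$
is linear in $Z(V)=(V,F(V),E(V))$, and is minimal exactly at $\pm\mathbf e_m$. Moreover $F^i(\mathbf e_m)-F^i(-\mathbf e_m)=2\mathbf e_i$. By the first remark of section \ref{s-exist}, a small perturbation of the $\psi^i$, compactly supported away from $\pm\mathbf e_m$, ensures (\ref{N}). It changes neither these jumps nor the minimizers of $E-F^1_1+V_m$.

The constant $z=\frac12(Z(\mathbf e_m)+Z(-\mathbf e_m))$ is a relaxed solution of level $1/2$ with initial state $0$. Suppose that weak solutions satisfy $Z(U^n)\to z$. Then $N(U^n)\to\min N$ in $L^1_{loc}$. So there are functions $\chi_n$, with values $\pm1$ and weak limit $0$, such that $U^n-\chi_n\mathbf e_m\to0$ in $L^2_{loc}$. Since $F$ has linear growth, equation (\ref{system}) gives
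$$
\partial_t\chi_n\,\mathbf e_m+\partial_i\chi_n\,\mathbf e_i\to0\qquad\text{in }H^{-1}_{loc}.
$$
The vectors $\mathbf e_m,\mathbf e_1,\dots,\mathbf e_d$ are independent, so $\nabla_{t,x}\chi_n\to0$ in $H^{-1}_{loc}$. Also $\chi_n\to0$ in $H^{-1}_{loc}$ by compactness. Hence $\chi_n\to0$ in $L^2_{loc}$, which contradicts $|\chi_n|=1$. \qed

\end{document}
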